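# Localised hexagons and quasipatterns bifurcate from every generic planar Turing instability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that exponentially localised hexagon patches bifurcate from the homogeneous state at every non-degenerate Turing instability of a planar reaction–diffusion system with non-zero quadratic coefficient. The system may have any number of components, may include cross-diffusion, and need not be variational. The same holds for localised quasipatterns with 12-, 18-, 24-, … fold symmetry. The proof adapts the spectral localisation and rescaling used by Ehrnström and Groves for lump solitary waves. It uses no computer assistance.

## 1. Introduction

### 1.1 The problem and previous results

Stationary patches of hexagons surrounded by a uniform state occur in many pattern-forming systems. The standard model is the Swift–Hohenberg equation
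$$0=-(1+\Delta)^2u-\mu u+\nu u^2-u^3,\qquad x\in\mathbb R^2. \tag{1.1}$$
Lloyd, Sandstede, Avitabile and Champneys [14] found numerically that such patches bifurcate from $u=0$ at the Turing point $\mu=0$. Proving this, for (1.1) or for reaction–diffusion systems, has remained open; see [10, 11] and the survey [2, §5]. The best results known to me are the following.

* **Radial solutions.** Radially symmetric spots and rings bifurcate at $\mu=0$ (Lloyd and Sandstede [13], McCalla and Sandstede [15]).
* **Fronts.** Hexagon fronts with a straight interface exist near onset (Doelman, Sandstede, Scheel and Schneider [7], Hilder and Jansen [9]). They are not localised.
* **Truncated equations.** Hill, Bramburger and Lloyd [10] constructed dihedral patches for two-component systems truncated to finitely many angular Fourier modes. Their parameter range depends on the truncation, and the result does not extend to the full equations. They name two obstacles to a treatment by Cartesian amplitude equations: justifying the reduction, and finding a localised solution of the amplitude equations.
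* **Formal asymptotics.** Hill and Lloyd [11] formally obtained localised hexagons and twelve-fold quasipatterns.
* **Computer-assisted proofs.** Non-radial localised solutions of (1.1) have been validated at particular parameter values (Cadiot, Lessard and Nave [3], Blanco and Cadiot [1]). The recent preprint [18] also concerns hexagonal patches of the Swift–Hohenberg equation and cites computational certificates. I have not had access to its full text.

We overcome both obstacles named in [10] and prove the bifurcation for general systems, without truncation.

### 1.2 Setting

We consider
$$\Delta u+f(u,\nabla u,\mu)=0,\qquad u:\mathbb R^2\to\mathbb R^n. \tag{1.2}$$
Here $f$ is smooth near the origin and $f(0,0,\mu)=0$. We assume that $f$ is isotropic: it is unchanged when one element of $O(2)$ is applied to all the gradients $\nabla u_1,\dots,\nabla u_n$. Every steady reaction–diffusion system $\nabla\cdot(\mathbf D(u,\mu)\nabla u)+\mathbf f(u,\mu)=0$ with $\mathbf f(0,\mu)=0$ and $\mathbf D(0,0)$ invertible takes this form after multiplication by $\mathbf D^{-1}$.

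Put $L(s,\mu)=sI-f_u(0,0,\mu)$ and $d(s,\mu)=\det L(s,\mu)$. We scale the critical wave number to $1$.

**(H1) Turing point.** The only zero of $d(\cdot,0)$ in $[0,\infty)$ is $s=1$. At $(1,0)$ we have $d_s=0$, $d_{ss}\ne0$ and $d_\mu\neq0$.

From now on $d_{ss}$ and $d_\mu$ denote the values at $(1,0)$. Under (H1) the adjugate of $L(1,0)$ has rank one. Write it as $\mathbf e\,\mathbf e_*^T$, so that $\mathbf e$ and $\mathbf e_*$ are right and left null vectors of $L(1,0)$.

By isotropy, the quadratic part of $f$ at $\mu=0$ is
$$Q(u,u)=Q_0(u,u)+\sum_{a,b}Q_1^{ab}\,\nabla u_a\cdot\nabla u_b,$$
where $Q_0$ and $Q_1=(Q_1^{ab})$ are symmetric bilinear maps $\mathbb R^n\times\mathbb R^n\to\mathbb R^n$. Define
$$\mathfrak b=d_{ss}^{-1}\,\mathbf e_*\cdot\big(Q_0+\tfrac12Q_1\big),\qquad \sigma=2d_{ss}/d_\mu .$$

**(H2) Non-zero quadratic coefficient.** $\mathfrak b(\mathbf e,\mathbf e)\neq0$.

Replacing $(\mathbf e,\mathbf e_*)$ by $(\lambda\mathbf e,\lambda^{-1}\mathbf e_*)$, we normalise $\mathfrak b(\mathbf e,\mathbf e)=1$. The hypotheses of [10] imply (H1) and (H2).

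Let $\varrho$ be the rotation by $2\pi/3$. For $j\in\mathbb Z/3$ set
$$k_j=\varrho^{j-1}(1,0),\qquad \partial_j=k_j\cdot\nabla,\qquad A_j=A\circ\varrho^{1-j},$$
where $A$ is any function on $\mathbb R^2$. Let $X_j$ be the Hilbert space with norm $\|F\|_{X_j}^2=\|F\|_{L^2}^2+\|\partial_jF\|_{L^2}^2$. The real amplitude equations are
$$(1-\partial_j^2)A_j=A_{j+1}A_{j+2},\qquad j=1,2,3. \tag{1.3}$$

### 1.3 Results

**Theorem 1.** There is a non-empty compact set $\mathcal A\subset X_1$ of solutions $A$ of (1.3). Each is continuous, strictly positive, even in both Cartesian coordinates, and tends to $0$ at infinity. Each satisfies $A(0)=\max A\ge1$.

Let $N$ be a positive multiple of $6$. Let $\gamma_l$ be the rotation by $2\pi l/N$, and put $\kappa_l=\gamma_lk_1$. Let $D_N$ be the group generated by $\gamma_1$ and the reflection in the horizontal axis.

**Theorem 2.** Assume (H1) and (H2), and let $N$ be a positive multiple of $6$. There are $\varepsilon_0>0$ and a compact connected set $\Gamma\subset\mathbb R\times H^3(\mathbb R^2;\mathbb R^n)$ containing $(0,0)$ with the following properties.

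1. Every other point of $\Gamma$ has the form $(\sigma\varepsilon^2,u)$ with $0<\varepsilon\le\varepsilon_0$, and every such $\varepsilon$ occurs. The function $u$ is a non-zero, smooth, $D_N$-invariant, exponentially decaying solution of (1.2) with $\mu=\sigma\varepsilon^2$.
2. Uniformly over these points, as $\varepsilon\to0$,
$$\inf_{A\in\mathcal A}\ \sup_{x\in\mathbb R^2}\Big|\,u(x)-\varepsilon^2\sum_{l=0}^{N-1}A(\varepsilon\gamma_l^{-1}x)\cos(\kappa_l\cdot x)\,\mathbf e\,\Big|=o(\varepsilon^2).$$
3. For small $\varepsilon$, the symmetry group of $u$ in $O(2)$ is exactly $D_N$. In particular, $u$ is not radial.

The case $N=6$ gives hexagon patches, and $N=12,18,\dots$ give localised quasipatterns.

**Example.** Write (1.1) as a system for $(u,(1+\Delta)u)$. Then $d=(s-1)^2+\mu$, $\sigma=4$ and $\mathbf e=(2/\nu,0)$. Hence for every $\nu\ne0$ and every sufficiently small $\mu>0$, equation (1.1) has an exponentially localised solution
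$$u(x)=\frac\mu\nu\sum_{j=1}^3A_j\big(\tfrac12\sqrt\mu\,x\big)\cos(k_j\cdot x)+o(\mu),\qquad A\in\mathcal A .$$

We do not claim that $\mathcal A$ is a single point, that $\Gamma$ is a curve, or that the patches are stable.

### 1.4 Method

The strategy comes from Ehrnström and Groves [8], who construct lumps of the full-dispersion KP equation. They restrict the spectrum to a cone at the critical wave vector, absorb the exact dispersion relation in a Fourier multiplier, and rescale. This places the problem on subspaces that exhaust one fixed anisotropic energy space. They then solve the limit problem by an argument that survives perturbation *without uniqueness or non-degeneracy of the limit solution*. That feature is essential here, since neither property is known for (1.3).

Section 6 carries out this scheme for a circle of critical wave vectors. The robust argument in [8] is minimisation on a natural constraint set. Since (1.2) need not have an energy, we replace it by its topological counterpart and show that $\mathcal A$ has degree $-1$.

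Each equation in (1.3) controls only one derivative, so compactness is the main difficulty. We obtain it from an invariant cone generated by indicator functions of hexagons (Sections 3 and 4). This cone is a variant of Sherman's cone of unimodal functions [17]. Section 5 transfers the degree from the cone to the whole space, in the spirit of Dancer's work on demi-interior points [4].

## 2. The amplitude map

We normalise the Fourier transform by $F(x)=\int\hat F(k)e^{ik\cdot x}dk$, and write $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$.

Define linear functions $x_j=k_j\cdot x$ and $y_j$, where $y_j(k_j)=0$ and $y_j(k_{j\pm1})=\pm1$. Then
$$y_1+y_2+y_3=0,\qquad x_j=\tfrac12(y_{j+2}-y_{j+1}).$$
Up to a constant factor in $y_1$, the pair $(x_1,y_1)$ gives the Cartesian coordinates. Set
$$G_jF=(1-\partial_j^2)^{-1}F=\tfrac12\int_{\mathbb R} e^{-|t|}F(\cdot+tk_j)\,dt .$$
Thus $\langle G_jF,\phi\rangle_{X_j}=\langle F,\phi\rangle$, where an unlabelled inner product is that of $L^2$.

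For $F\in X_j$ let $s_F(y)=\sup_{\{y_j=y\}}|F|^2$. The one-dimensional Sobolev inequality gives
$$\int s_F(y)\,dy\le C\|F\|_{X_j}^2. \tag{2.1}$$

**Lemma 2.1.** For $F\in X_2$ and $F'\in X_3$,
$$\|FF'\|_{L^2}+\operatorname*{ess\,sup}_y\int_{\{y_1=y\}}|FF'|\,dx_1\le C\|F\|_{X_2}\|F'\|_{X_3}.$$
The map $(F,F')\mapsto G_1(FF')$ is bounded into $X_1\cap C_0(\mathbb R^2)$. With either argument fixed, it is compact into $X_1$.

*Proof.* We have $|FF'|^2\le s_F(y_2)s_{F'}(y_3)$. Integrating over the plane gives the first bound. The Cauchy–Schwarz inequality along horizontal lines gives the second. The bounds in $X_1$ and $L^\infty$ follow. Density of Schwartz functions shows that $G_1(FF')\in C_0$.

For compactness we may assume, by density, that $\hat F\in C_c^\infty$. The operator is then equivalent to the operator on $L^2$ with kernel
$$\hat F(\xi-\xi')\big/\big(\langle k_1\cdot\xi\rangle\langle k_3\cdot\xi'\rangle\big).$$
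On the support of this kernel the denominator is at least $c\langle\xi\rangle$. So the part with $|\xi|>R$ has norm $O(1/R)$, and the part with $|\xi|\le R$ is Hilbert–Schmidt. The other argument is treated in the same way. ∎

Let $E$ be the real Hilbert space of those $A\in X_1(\mathbb R^2;\mathbb C^n)$ which are even in $y_1$ and satisfy $A(-x)=\overline{A(x)}$. Equivalently, $\hat A$ is $\mathbb R^n$-valued and even in its second variable. Define
$$B_0(A,\phi)=\tfrac12G_1\big[\mathfrak b(\bar A_2,\bar\phi_3)+\mathfrak b(\bar\phi_2,\bar A_3)\big]\mathbf e,\qquad T_0(A)=B_0(A,A).$$
Reflection in the horizontal axis exchanges $A_2$ and $A_3$. Hence $B_0:E\times E\to E$ is a bounded symmetric bilinear map, and each operator $B_0(A,\cdot)$ is compact.

Let $E_r$ consist of the real scalar functions in $X_1$ that are even in $y_1$ and even in $x_1$. Let $E_i$ consist of those that are even in $y_1$ and odd in $x_1$. For $A\in E_r$,
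$$T_0(A\mathbf e)=T(A)\mathbf e,\qquad\text{where } T(A)=G_1(A_2A_3).$$
Fixed points of $T$ solve (1.3).

## 3. An invariant cone

A *hexagon* is a set
$$H(h_1,h_2,h_3)=\{x:|y_j|\le h_j,\ j=1,2,3\},\qquad h_j\ge0 .$$
Replacing $h_j$ by $\min(h_j,h_{j+1}+h_{j+2})$ does not change this set. Therefore the hexagons are exactly the Minkowski sums
$$\sum_j[-a_j,a_j]k_j=H(a_2+a_3,\ a_3+a_1,\ a_1+a_2),\qquad a_j\ge0. \tag{3.1}$$
They include the parallelograms $P(h,h')=\{|y_2|\le h,\ |y_3|\le h'\}$. The class of hexagons is closed under intersection and under addition of segments $[-c,c]k_j$.

Let $\mathcal K$ be the closed convex cone in $L^2(\mathbb R^2;\mathbb R)$ generated by the indicator functions of hexagons. It is invariant under $D_6$, and its elements are even and non-negative.

For $v\in\{\pm k_1,\pm k_2,\pm k_3\}$, let $\Sigma_v$ be the open sector of opening $2\pi/3$ bisected by $v$. For example, $\Sigma_{k_1}=\{y_2<0<y_3\}$. Every $F\in\mathcal K$ satisfies
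$$F(x)\le F(\lambda x)\quad\text{a.e., for }0<\lambda<1, \tag{3.2}$$
$$F(x+hv)\le F(x)\quad\text{a.e. in }\Sigma_v,\text{ for }h>0. \tag{3.3}$$
Indeed, moving from $\lambda x$ to $x$, or from $x\in\Sigma_v$ to $x+hv$, decreases no $|y_j|$. So both inequalities hold for the generators, and they pass to limits.

Put $S_{j,\ell}F=\int_{-\ell}^\ell F(\cdot+tk_j)\,dt$. Then
$$G_j=\tfrac12\int_0^\infty e^{-\ell}S_{j,\ell}\,d\ell. \tag{3.4}$$

**Lemma 3.1.** The operators $S_{j,\ell}$ and $G_j$ preserve $\mathcal K$. If $F,F'\in\mathcal K$ and $FF'\in L^2$, then $FF'\in\mathcal K$.

*Proof.* Let $Z=H(h_1,h_2,h_3)$ and $Z_s=\{x:x+[-s,s]k_1\subset Z\}$. Then $Z_s=H(h_1,h_2-s,h_3-s)$ for $s\le\min(h_2,h_3)$, and $Z_s$ is empty otherwise.

By convexity, for $0<s\le\ell$ we have $S_{1,\ell}1_Z(x)\ge2s$ exactly when $x\in Z_s+[s-\ell,\ell-s]k_1$. The layer-cake formula and (3.4) give
$$S_{1,\ell}1_Z=2\int_0^\ell1_{Z_s+[s-\ell,\ell-s]k_1}\,ds,\qquad G_11_Z=\int_0^\infty\!\!\int_0^\infty e^{-s-c}\,1_{Z_s+[-c,c]k_1}\,ds\,dc. \tag{3.5}$$
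This proves the first assertion.

The product $FF'$ is an $L^1$-limit of finite positive combinations of generators. The mollifier $(2\ell)^{-2}S_{1,\ell}S_{2,\ell}$ is bounded from $L^1$ to $L^2$, so it maps $FF'$ into $\mathcal K$. Now let $\ell\to0$. ∎

Thus $T$ preserves the closed convex cone $\mathcal C=\mathcal K\cap E_r$. We define
$$\mathcal A=\{A\in\mathcal C\setminus\{0\}:A=T(A)\}.$$

**Lemma 3.2.** $T$ maps bounded subsets of $\mathcal C$ to relatively compact sets.

*Proof.* Let $(A^i)$ be bounded in $\mathcal C$, and put $W^i=A^i_2A^i_3$.

The lines $y_j=0$ cut the plane into six open sectors. In each of them, (3.3) shows that the derivatives of $A^i$ in two independent directions are non-positive measures. Testing against cut-off functions bounds $A^i$ in $BV_{\rm loc}$ of each sector. So a subsequence converges almost everywhere. Along it, $W^i$ converges almost everywhere and is bounded in $L^2$. It therefore converges in $L^1_{\rm loc}$.

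By (3.2) and (2.1),
$$A^i(x)^2\le\int_0^1s_{A^i}(\lambda y_1)\,d\lambda\le C/|y_1|.$$
Hence $(A^i_j)^2\le C/|y_j|$, and the $L^2$ norm of $W^i$ outside $P(R,R)$ is at most $CR^{-1/2}$.

For $F=W^i-W^{i'}$, Lemma 2.1 bounds $G_1F$ in $L^2\cap L^\infty$. Thus
$$\|G_1F\|_{X_1}^2=\langle F,G_1F\rangle\le C\|F\|_{L^1(P(R,R))}+CR^{-1/2}.$$
So $T(A^i)$ is a Cauchy sequence along the subsequence. ∎

## 4. A priori bounds

Let
$$g=\prod_j(1-|y_j|)_+=\int_{[0,1]^3}1_{H(h)}\,dh .$$
This function lies in $\mathcal K$. It is continuous, compactly supported and $D_6$-invariant.

**Proposition 4.1.** There is a constant $C$ such that every solution $(A,\tau)\in(\mathcal C\setminus\{0\})\times[0,\infty)$ of
$$A=G_1(A_2A_3+\tau g) \tag{4.1}$$
satisfies $A>0$ everywhere and $\tau+\|A\|_{L^\infty}+\|A\|_{X_1}\le C$.

*Proof.* By Lemma 2.1, $A\in C_0(\mathbb R^2)$. Thus $A_j$ is $C^2$ along each line in direction $k_j$, and $(1-\partial_j^2)A_j=A_{j+1}A_{j+2}+\tau g$ holds pointwise.

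**Step 1: local mass.** Let $2p(y)$ be the value of $A$ at the point $x_1=0$, $y_1=y$. By (3.2), $p$ is even and non-increasing in $|y|$, and $M:=p(0)=\frac12\max A>0$.

Since $A$ is $G_1$ of a non-negative function, $A(x+tk_1)\le e^{|t|}A(x)$. Hence
$$2e^{-|x_j|}p(y_j)\le A_j(x)\le2e^{|x_j|}p(y_j). \tag{4.2}$$
Moreover,
$$p(y)=\tfrac14\int_{\{y_1=y\}}e^{-|x_1|}(A_2A_3+\tau g)\,dx_1. \tag{4.3}$$

Put $p_r=p1_{[-r,r]}$ and $\alpha(r)=\int p_r$. On $P(r,r)$ we have $|x_1|+|x_2|+|x_3|\le4r$. So the contribution of $A_2A_31_{P(r,r)}$ to (4.3) lies between $e^{-4r}(p_r*p_r)(y)$ and $e^{4r}(p_r*p_r)(y)$.

In particular, $p\ge e^{-4r}p_r*p_r$. Thus positivity of $p$ on $(-r,r)$ implies positivity on $(-2r,2r)$. It follows that $p>0$, and then $A>0$ by (4.2).

Integrating the same inequality gives $\alpha(2r)\ge e^{-4r}\alpha(r)^2$. Monotonicity gives $\alpha(2r)\le2\alpha(r)$. Therefore
$$\alpha(r)\le2e^{4r}. \tag{4.4}$$
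Since (4.3) implies $\alpha(1)\ge c\tau$, this bounds $\tau$.

Now apply $\log\alpha(r)\le\frac12\log\alpha(2r)+2r$ three times, and then use (4.4) at $8r$. This gives the sharper bound
$$\alpha(r)\le2^{1/8}e^{10r}. \tag{4.5}$$

**Step 2: the supremum.** Fix $r=1/400$. By (4.4), $p(r/2)\le C$.

Suppose that $|y_1(x)|\le r/2$ and $x\notin P(r,r)$. Then both $|y_2|$ and $|y_3|$ exceed $r/2$. Choose $\lambda\in(0,1)$ with $|y_2(\lambda x)|=r/2$. Since $x_2=y_1+y_2/2$, we have $|x_2(\lambda x)|\le r$. So (3.2) and (4.2) give $A_2(x)\le2e^rp(r/2)\le C$. The same bound holds for $A_3(x)$.

Using (4.3) for $|y|\le r/2$, and monotonicity for $|y|>r/2$, we obtain
$$p\le e^{4r}p_r*p_r+C\quad\text{on }\mathbb R.$$
Applying this twice,
$$M\le e^{4r}\int p_r^2+C\le e^{8r}\int p_r\,(p_r*p_r)+C .$$

Let $q=M1_{[-\ell,\ell]}$, where $2\ell M=\alpha(r)$. Since $0\le p_r\le M$ and $\int p_r=\int q$, we have $\int p_r\phi\le\int q\phi$ for every even $\phi$ that is non-increasing in $|y|$. Convolutions of non-negative functions of this type are again of this type. Replacing the three factors one at a time gives
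$$\int p_r\,(p_r*p_r)\le\int q\,(q*q)=\tfrac34M\alpha(r)^2 .$$
By (4.5),
$$M\le\tfrac34\,2^{1/4}e^{28r}M+C\le0.96\,M+C .$$
Hence $M\le C$.

**Step 3: a stability inequality in sectors.** Fix one of the six directions $v$, and put $\eta=\min\{\operatorname{dist}(\cdot,\mathbb R^2\setminus\Sigma_v),R\}$. We claim that
$$Y:=\sum_j\|\eta A_j\|_{X_j}^2\ge6\int\eta^2A_1A_2A_3. \tag{4.6}$$
By symmetry we may take $v=k_1$. For $h>0$ put
$$\zeta_j=A_j-A_j(\cdot+hv),\qquad \tilde A_j=\tfrac12\big(A_j+A_j(\cdot+hv)\big).$$
Applying (3.3) to $A_j$ and to $g$, we find that in $\Sigma_v$
$$\zeta_j\ge0,\qquad(1-\partial_j^2)\zeta_j\ge\tilde A_{j+1}\zeta_{j+2}+\tilde A_{j+2}\zeta_{j+1}. \tag{4.7}$$

Suppose $\zeta_1$ vanished at some $x\in\Sigma_v$. By the one-dimensional strong maximum principle it would vanish on $x+[0,\infty)k_1$. Then $A$ would be periodic on this half-line, which contradicts $0<A\in C_0$. So $\zeta_1>0$ in $\Sigma_v$. For $j=2,3$ the right side of (4.7) is now strictly positive, which excludes zeros of $\zeta_j$ in $\Sigma_v$.

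We use Picone's argument. Put $\phi_j=\eta A_j$ and test (4.7) with $\phi_j^2/(\zeta_j+\delta)\in X_j$, extended by zero outside $\Sigma_v$. The elementary inequality
$$\partial_j\zeta_j\;\partial_j\big(\phi_j^2/(\zeta_j+\delta)\big)\le(\partial_j\phi_j)^2$$
and monotone convergence as $\delta\downarrow0$ give
$$Y\ge\sum_j\int_{\Sigma_v}\tilde A_j\Big(\phi_{j+1}^2\frac{\zeta_{j+2}}{\zeta_{j+1}}+\phi_{j+2}^2\frac{\zeta_{j+1}}{\zeta_{j+2}}\Big)\ge2\sum_j\int\tilde A_j\phi_{j+1}\phi_{j+2}.$$
Letting $h\to0$ proves (4.6).

**Step 4: the $X_1$ norm.** Let $a=\|A\|_{L^2}^2$. Test the equation for $A_j$ with $\eta^2A_j$ and sum over $j$. Using $|\nabla\eta|\le1$, Steps 1 and 2, and (4.6), we get
$$Y=3\int\eta^2A_1A_2A_3+\sum_j\int\big(\tau g\eta^2A_j+A_j^2(\partial_j\eta)^2\big)\le\tfrac12Y+C+3a .$$
Thus $Y\le C+6a$, uniformly in $R$.

Every $x$ satisfies $\operatorname{dist}(x,\mathbb R^2\setminus\Sigma_v)\ge|x|/2$ for at least one $v$. Letting $R\to\infty$ and summing over the six directions gives
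$$\tfrac34\int|x|^2A^2\le C+36a .$$
Splitting the integral for $a$ at $|x|=10$, we find
$$a\le100\pi\|A\|_{L^\infty}^2+\tfrac1{100}(C+48a).$$
So $a\le C$. Finally, $\|A\|_{X_1}^2=\int A_1A_2A_3+\tau\int gA\le C$. ∎

We now identify $\mathcal A\subset\mathcal C\subset E_r$ with their images in $E$ under $A\mapsto A\mathbf e$. Let $\Pi:E\to\mathcal C$ be the nearest-point projection. It is non-expansive and fixes $0$.

**Proposition 4.2.** The set $\mathcal A$ is compact. For every bounded open $\Omega\subset E$ with $\mathcal A\subset\Omega$ and $0\notin\overline\Omega$, the Leray–Schauder degree $\deg(I-T_0\Pi,\Omega)$ equals $-1$.

*Proof.* We follow the usual scheme for superlinear problems in cones (cf. [5]). The map $T_0\Pi$ is compact by Lemma 3.2, and its fixed points are $\{0\}\cup\mathcal A$.

Since $\|T_0\Pi A\|\le C\|A\|^2$, the fixed point $0$ is isolated and has index $1$. Together with Proposition 4.1, this shows that $\mathcal A$ is compact.

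Fixed points of $T_0\Pi+\tau G_1g$, for $\tau\geq0$, lie in $\mathcal C$ and solve (4.1). They are uniformly bounded, and there are none for large $\tau$. Hence the degree on a large ball is $0$. Additivity of the degree gives the result. ∎

In particular, $\mathcal A\neq\emptyset$. For $A\in\mathcal A$, the equation gives $\max A\le(\max A)^2$, so $\max A\ge1$. This proves **Theorem 1**.

## 5. From the cone to the whole space

The perturbation in Section 6 need not preserve $\mathcal C$. We therefore need to remove the projection $\Pi$ from Proposition 4.2. The three lemmas of this section allow us to do so.

**Lemma 5.1.** For $A\in\mathcal A$, the convex cone $\bigcup_{\lambda>0}\lambda(\mathcal C-A)$ is dense in $E_r$.

*Proof.* Let $\mathcal K^*=\{\psi\in L^2:\langle\psi,F\rangle\ge0\text{ for all }F\in\mathcal K\}$. Define
$$\Phi_j=\{F\in\mathcal K:\ \langle\psi,F\rangle=0\text{ whenever }\psi\in\mathcal K^*\text{ and }\langle\psi,A_j\rangle=0\}.$$
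These sets are closed, are permuted by $\varrho$, and satisfy $A_j\in\Phi_j$. They have two further properties.

(a) Suppose $t\mapsto F_t\in\mathcal K$ is continuous and $\int F_t\,d\mathfrak n(t)\in\Phi_j$ for a positive measure $\mathfrak n$. Then $F_t\in\Phi_j$ for all $t\in\operatorname{supp}\mathfrak n$. This is immediate from the definition.

(b) Let $F\in\Phi_2$ and $F'\in\Phi_3$ be bounded. If $\psi\in\mathcal K^*$ and $\langle\psi,A_2A_3\rangle=0$, then $\langle\psi,FF'\rangle=0$. Moreover, $G_1(FF')\in\Phi_1$.

To prove (b), note that $\psi A_3\in\mathcal K^*$ by Lemma 3.1. It annihilates $A_2$, and hence $F$. Then $\psi F\in\mathcal K^*$ annihilates $A_3$, and hence $F'$. For the last assertion of (b), apply this to $G_1\psi$, where $\psi\in\mathcal K^*$ annihilates $A_1$.

*We show that $\Phi_1$ contains the indicator of every hexagon.* Let $W=A_2A_3$. By (3.4) and (a), $S_{1,\ell}W\in\Phi_1$ for all $\ell$. As $\ell\to\infty$, these continuous functions increase to $m(y_1)$, where
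$$m(y)=\int_{\{y_1=y\}}W\,dx_1 .$$
The function $m$ is positive, integrable and even. It is bounded by Lemma 2.1, and non-increasing in $|y|$ by (3.2). By (b) and dominated convergence,
$$G_1\big(m(y_2)m(y_3)\big)\in\Phi_1 .$$

Write $m(y)=\int1_{\{|y|\le h\}}\,d\mathfrak n(h)$ almost everywhere. The support of $\mathfrak n$ is unbounded because $m>0$. By (a), $G_11_{P(h,h)}\in\Phi_1$ for arbitrarily large $h$.

By (3.5) and (a), $\Phi_1$ then contains the indicator of $P(h-s,h-s)+[-c,c]k_1$ for all $0\le s<h$ and $c\ge0$. By (3.1), it therefore contains $1_{H(h,R,R)}$ for *all* $0<h\le2R$.

Given $h,h'>0$, put $R=h+h'$. Then $H(R,h,R)\cap H(R,R,h')=P(h,h')$. So (b) gives $G_11_{P(h,h')}\in\Phi_1$.

Apply (3.5) and (a) again, now at $s=0$. We find that $\Phi_1$ contains the indicator of $P(h,h')+[-c,c]k_1$ for all $h,h'>0$ and $c\ge0$. By (3.1) and closedness, it contains the indicator of every hexagon. The same then holds for $\Phi_2$ and $\Phi_3$.

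*Conclusion.* Suppose the lemma is false. By Hahn–Banach there is $\psi\in E_r\setminus\{0\}$ with $\langle\psi,F-A\rangle_{X_1}\ge0$ for all $F\in\mathcal C$. Taking $F=0$ and $F=2A$ gives
$$\langle\psi,A_2A_3\rangle=\langle\psi,A\rangle_{X_1}=0 .$$
If $F\in\mathcal K$ and $F^\sharp$ is its reflection in the horizontal axis, then $G_1(F+F^\sharp)\in\mathcal C$. This shows that $\psi\in\mathcal K^*$. By (b) with $F=F'=1_Z$, we get $\int_Z\psi=0$ for every hexagon $Z$.

Thus the push-forward of $\psi\,dx$ under the proper map $x\mapsto(|y_1|,|y_2|,|y_3|)$ vanishes on all boxes $\prod_j[0,h_j]$. It is therefore zero. This map identifies only the points $x$ and $-x$, because $2y_1y_2=y_3^2-y_1^2-y_2^2$. Since $\psi$ is even, $\psi=0$. This is a contradiction. ∎

Put $T^r=\operatorname{Re}T_0:E\to E_r$. It agrees with $T_0$ on $\mathcal C$.

**Lemma 5.2.** For all $\phi$ in a neighbourhood of $\mathcal A$ in $E$,
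$$\operatorname{dist}(T^r\phi,\mathcal C)\le\tfrac12\operatorname{dist}(\phi,\mathcal C).$$

*Proof.* Fix $A\in\mathcal A$. The derivative $K=DT^r(A)$ is compact and takes values in $E_r$. The sets $\lambda(\mathcal C-A)$ increase with $\lambda$. By Lemma 5.1, we can therefore fix $\lambda$ so that the image of the unit ball under $K$ lies within distance less than $1/4$ of $\lambda(\mathcal C-A)$.

Let $\|\phi-A\|\le\delta$ and $t=\|\phi-\Pi\phi\|$. Then $t\le\delta$ and $\|\Pi\phi-A\|\le\delta$. Choose $F\in\mathcal C$ with
$$\|K(\phi-\Pi\phi)-\lambda t(F-A)\|\le t/4 .$$
For $\delta\le1/\lambda$, the point $F'=(1-\lambda t)T^r\Pi\phi+\lambda tF$ belongs to $\mathcal C$. We have
$$T^r\phi-F'=\big[T^r\phi-T^r\Pi\phi-K(\phi-\Pi\phi)\big]+\big[K(\phi-\Pi\phi)-\lambda t(F-A)\big]+\lambda t\,(T^r\Pi\phi-A).$$
The norm of the right side is at most $(C\delta+\frac14+C\lambda\delta)t$. This is at most $t/2$ when $\delta$ is small. ∎

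For $P\in E_r$ and $\psi\in E_i$, we have $\operatorname{Im}T_0((P+i\psi)\mathbf e)=-(K_P\psi)\mathbf e$, where
$$K_P\psi=G_1(P_2\psi_3+\psi_2P_3).$$

**Lemma 5.3.** For all $P$ in a neighbourhood of $\mathcal A$ in $E_r$ and all $s\in[0,1]$, the operator $I+sK_P$ is invertible on $E_i$.

*Proof.* The operator $K_P$ is compact and depends continuously on $P$, and $\mathcal A\times[0,1]$ is compact. So it suffices to prove injectivity for $P=A\in\mathcal A$.

The function $\beta=\partial_1A/A$ satisfies $|\beta|\le1$ and $\partial_1\beta+\beta^2=1-A_2A_3/A$. Put $\vartheta=\psi/A$. Integrating $(\partial_1\psi-\beta\psi)^2$ by parts along horizontal lines gives
$$\|\psi\|_{X_1}^2=\int A^2(\partial_1\vartheta)^2+\int A_1A_2A_3\,\vartheta^2 .$$
Averaging over the three rotations, we obtain
$$\langle\psi,(I+K_A)\psi\rangle_{X_1}=\int A^2(\partial_1\vartheta)^2+\tfrac13\int A_1A_2A_3\,(\vartheta_1+\vartheta_2+\vartheta_3)^2 .$$
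If this vanishes, then $\vartheta$ is independent of $x_1$. Since $\vartheta$ is odd in $x_1$, it is then zero.

Hence the quadratic form of $I+sK_A=(1-s)I+s(I+K_A)$ is positive on non-zero vectors. ∎

## 6. Spectral localisation and rescaling

Fix $N$. Constants below are independent of the small parameter $\varepsilon>0$.

### 6.1 The rescaled equation

Put $\mu=\sigma\varepsilon^2$, and define
$$\omega(k)=\big(1+\varepsilon^{-2}(|k|-1)^2\big)^{1/2},\qquad w=\tfrac12\langle k\rangle^2\omega,\qquad M_\varepsilon(k)=\varepsilon^2L(|k|^2,\sigma\varepsilon^2)^{-1}.$$
Near the unit circle, (H1) gives
$$d(|k|^2,\sigma\varepsilon^2)=2d_{ss}\big((|k|-1)^2+\varepsilon^2\big)\big(1+O(\,\big||k|-1\big|+\varepsilon^2)\big).$$
Away from the circle, $|L^{-1}|\le C\langle k\rangle^{-2}$. Writing $\xi_1=k_1\cdot\xi$, we conclude that
$$|M_\varepsilon|\le C\omega^{-2},\qquad M_\varepsilon(k_1+\varepsilon\xi)\to\frac{\mathbf e\,\mathbf e_*^T}{2d_{ss}\langle\xi_1\rangle^2},\qquad w(k_1+\varepsilon\xi)\to\langle\xi_1\rangle. \tag{6.1}$$
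Both limits, taken as $\varepsilon\to0$, are locally uniform in $\xi$.

Write $f=f_u(0,0,\mu)u+Q(u,u)+\tilde f(z,\mu)$, where $z=(u,\nabla u)$. With $u=\varepsilon^2U$ and $D=-i\nabla$, equation (1.2) becomes
$$U=M_\varepsilon(D)Q(U,U)+\mathcal R_\varepsilon(U),\qquad\mathcal R_\varepsilon(U)=\varepsilon^{-4}M_\varepsilon(D)\tilde f(\varepsilon^2U,\varepsilon^2\nabla U,\sigma\varepsilon^2). \tag{6.2}$$
We work in the space $H^3_N$ of real $D_N$-invariant functions in $H^3$. Their Fourier transforms are real and $D_N$-invariant.

Let $\Lambda=\{\kappa_0,\dots,\kappa_{N-1}\}$ and $\mathcal S=\{k:|\arg k|<\pi/N\}$. Define $I_\varepsilon:H^3_N\to E$ by
$$\langle\xi_1\rangle\,\widehat{I_\varepsilon U}(\xi)=\varepsilon^2\,(1_{\mathcal S}\,w\,\hat U)(k_1+\varepsilon\xi).$$
This is an isomorphism onto the subspace $E_\varepsilon\subset E$ of functions whose Fourier transforms vanish outside $(\mathcal S-k_1)/\varepsilon$. These subspaces exhaust $E$ as $\varepsilon\to0$; they correspond to the spaces $\tilde Y_\varepsilon$ of [8].

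Let $J_\varepsilon:E\to H^3_N$ be the orthogonal projection onto $E_\varepsilon$ followed by $I_\varepsilon^{-1}$. Set
$$\|U\|_\varepsilon:=\|I_\varepsilon U\|_E=c_N\,\varepsilon\,\|w\hat U\|_{L^2},$$
where $c_N>0$ depends only on $N$. Then $\|J_\varepsilon A\|_\varepsilon\le\|A\|_E$. Finally define
$$B_\varepsilon(A,\phi)=I_\varepsilon M_\varepsilon(D)Q(J_\varepsilon A,J_\varepsilon\phi),\qquad T_\varepsilon(A)=B_\varepsilon(A,A)+I_\varepsilon\mathcal R_\varepsilon(J_\varepsilon A).$$
If $A=T_\varepsilon(A)$, then $A\in E_\varepsilon$, and $U=J_\varepsilon A$ solves (6.2) with $\|U\|_\varepsilon=\|A\|_E$.

### 6.2 Uniform estimates

Put $\theta=(\langle k\rangle\omega)^{-1}$ and $\mathcal O=\{\frac12\le|k|\le\frac32\}$. Then
$$\int\theta^2\le C\varepsilon,\qquad\theta\le C\varepsilon\ \text{ where }\big||k|-1\big|\ge\tfrac18,\qquad\sup_{\mathcal O}\ \theta^2*\theta^2\le C\varepsilon^2. \tag{6.3}$$
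The first two bounds are immediate.

For the third, fix $k\in\mathcal O$ and consider the region where $|k'|$ and $|k-k'|$ both lie in $[\frac78,\frac98]$. There the triangle with sides $k$, $k'$, $k-k'$ is uniformly non-degenerate. So $k'\mapsto(|k'|,|k-k'|)$ is two-to-one, with Jacobian bounded away from zero. This region contributes at most
$$C\Big(\int_{\mathbb R}\frac{dt}{1+t^2/\varepsilon^2}\Big)^2\le C\varepsilon^2 .$$
The first two bounds in (6.3) control the rest of the integral.

**Lemma 6.1.** For $U,V\in H^3_N$, the function $W=M_\varepsilon(D)Q(U,V)$ satisfies
$$\|W\|_\varepsilon+\|W\|_{L^\infty}\le C\|U\|_\varepsilon\|V\|_\varepsilon .$$

*Proof.* Let $a=w|\hat U|$ and $a'=w|\hat V|$. Normalise both to have $L^2$ norm $1$. It suffices to prove
$$\|w\hat W\|_{L^2}\le C\varepsilon,\qquad\|\hat W\|_{L^1}\le C\varepsilon^2 .$$
The symbol of $Q$ is $Q_0-(k'\cdot k'')Q_1$. Hence
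$$|\hat W|\le C\omega^{-2}\,(\theta a)*(\theta a').$$
By (6.3), $\theta a$ and $\theta a'$ have $L^1$ norms at most $C\varepsilon^{1/2}$.

*Outside $\mathcal O$.* For $k=k'+k''\notin\mathcal O$ we have $w\omega^{-2}(k)\le C\varepsilon(\langle k'\rangle+\langle k''\rangle)$ and $\omega^{-2}(k)\le C\varepsilon^2$. Also $\langle k\rangle\theta\le1$ everywhere. Young's inequality bounds the two norms on this region by $C\varepsilon^{3/2}$ and $C\varepsilon^3$, respectively.

*On $\mathcal O$.* Here $w\omega^{-2}\le C$. The Cauchy–Schwarz inequality gives
$$\|(\theta a)*(\theta a')\|_{L^2(\mathcal O)}^2\le\sup_{\mathcal O}\theta^2*\theta^2\le C\varepsilon^2 .$$
Moreover,
$$\|\hat W\|_{L^1(\mathcal O)}\le C\iint\theta^2(k'+k'')\,\theta(k')\theta(k'')\,a(k')a'(k'')\,dk'\,dk''.$$
Where $k',k''\in\mathcal O$, apply Cauchy–Schwarz to the factors $a(k')\theta(k'')$ and $a'(k'')\theta(k')$, with weight $\theta^2(k'+k'')$. This bounds that part of the integral by $\sup_{\mathcal O}\theta^2*\theta^2\le C\varepsilon^2$.

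Elsewhere $\theta(k')\theta(k'')\le C\varepsilon$. That part is at most $C\varepsilon\,\|a*a'\|_{L^\infty}\int\theta^2\le C\varepsilon^2$. ∎

**Lemma 6.2.** On any ball $\|U\|_\varepsilon\le R$ with $R$ fixed, and for small $\varepsilon$,
$$\|\mathcal R_\varepsilon(U)-\mathcal R_\varepsilon(U')\|_\varepsilon\le C\varepsilon\|U-U'\|_\varepsilon,\qquad\|\mathcal R_\varepsilon(U)\|_{L^\infty}\le C\varepsilon^{1/2}.$$

*Proof.* From (6.3) and $\omega\ge c\langle k\rangle$ we have
$$\|U\|_{H^3}\le C\varepsilon^{-1}\|U\|_\varepsilon,\qquad\|U\|_{W^{1,\infty}}\le C\varepsilon^{-1/2}\|U\|_\varepsilon,\qquad\|M_\varepsilon(D)F\|_\varepsilon\le C\varepsilon\|F\|_{H^1}. \tag{6.4}$$
Thus $z=\varepsilon^2(U,\nabla U)$ satisfies $\|z\|_{H^1}\le C\varepsilon\|U\|_\varepsilon$ and $\|z\|_{L^\infty}\le C\varepsilon^{3/2}\|U\|_\varepsilon$.

By Taylor's theorem, on the ball we have
$$|\tilde f_z|\le C(|z|^2+|\mu||z|)\le C\varepsilon^3,\qquad|\tilde f_{zz}|\le C(|z|+|\mu|)\le C\varepsilon^{3/2}.$$
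The chain rule now gives
$$\|\tilde f(z,\mu)-\tilde f(z',\mu)\|_{H^1}\le C\varepsilon^3\|z-z'\|_{H^1}+C\varepsilon^{5/2}\|z-z'\|_{L^\infty}\le C\varepsilon^4\|U-U'\|_\varepsilon .$$
Both assertions follow from (6.4) and $\mathcal R_\varepsilon(0)=0$. ∎

### 6.3 Convergence to the amplitude map

**Lemma 6.3.** For each fixed $A\in E$, we have $B_\varepsilon(A,\cdot)\to B_0(A,\cdot)$ in operator norm as $\varepsilon\to0$.

*Proof.* By Lemmas 2.1 and 6.1 and density, we may assume that $\hat A$ is smooth and supported in $|\xi|\le R_0$. Then $U=J_\varepsilon A$ has spectrum in the discs of radius $\varepsilon R_0$ about the points of $\Lambda$, and $\|\hat U\|_{L^1}\le C$.

Let $\|\phi\|_E\le1$, $V=J_\varepsilon\phi$ and $k=k_1+\varepsilon\xi\in\mathcal S$. Since $|k-k'|\le2$ on the support of $\hat U(k-k')$,
$$\langle\xi_1\rangle\big|\widehat{B_\varepsilon(A,\phi)}(\xi)\big|\le C\varepsilon^2\int\Theta\,|\hat U(k-k')|\,(w|\hat V|)(k')\,dk',\qquad\Theta=\frac{\langle k\rangle}{\omega(k)\omega(k')}. \tag{6.5}$$

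*Large $\xi$.* We claim that $\Theta\le C/\langle\xi\rangle$ on the support of the integrand. For $|k|\ge4$ this follows from $\Theta\le C\varepsilon^2/|k|$.

For $|k|\le4$, choose $\kappa\in\Lambda$ with $|k-k'-\kappa|\le\varepsilon R_0$. The circles $|k|=1$ and $|k-\kappa|=1$ cross transversally, at the rotations of $\kappa$ by $\pm\pi/3$. Both crossing points belong to $\Lambda$, because $6$ divides $N$. Hence
$$\big||k|-1\big|+\big||k-\kappa|-1\big|\ge c\operatorname{dist}(k,\Lambda)=c\,\varepsilon|\xi| .$$
This gives $\omega(k)\omega(k')\ge c\langle\xi\rangle$ and proves the claim.

By Young's inequality, the region $|\xi|>R$ contributes at most $C/R$ to the norm of $B_\varepsilon(A,\phi)$. The same holds for $B_0(A,\phi)$, by the proof of Lemma 2.1.

*Bounded $\xi$.* Fix $R$ and let $|\xi|\le R$. If $\kappa\notin\{-k_2,-k_3\}$, then $|k_1-\kappa|\ne1$, so $\omega(k')\ge c/\varepsilon$ for small $\varepsilon$. By (6.5), these discs contribute $O(\varepsilon)$.

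In the two remaining terms, $k-k'$ and $k'$ lie within $O(\varepsilon)$ of $-k_2$ and $-k_3$, in either order. By the definition of $J_\varepsilon$ and the identity $\phi_j(-x)=\bar\phi_j(x)$,
$$\varepsilon^2\,\widehat{J_\varepsilon\phi}(-k_j+\varepsilon\xi')=(1+o(1))\,\widehat{\bar\phi_j}(\xi').$$
The factor $1+o(1)$ is independent of $\phi$ and converges uniformly for bounded $\xi'$. The same formula holds for $A$.

Since $k_2\cdot k_3=-\frac12$, the symbol of $Q$ tends uniformly to $Q_0+\frac12Q_1$ in these two terms. By (6.1), they converge on $|\xi|\le R$ to the two terms of $B_0(A,\phi)$, uniformly in $\phi$. Now let $R\to\infty$. ∎

These lemmas show that $T_\varepsilon$ is uniformly Lipschitz on bounded sets, and that $T_\varepsilon(A)\to T_0(A)$ for each $A$. For $\varepsilon>0$, the operators $I_\varepsilon$, $J_\varepsilon$ and $M_\varepsilon(D)$ depend strongly continuously on $\varepsilon$. Hence $(\varepsilon,A)\mapsto T_\varepsilon(A)$ is jointly continuous on bounded sets for small $\varepsilon$, including at $\varepsilon=0$.

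## 7. Proof of Theorem 2

We use the degree for strict set contractions ([16]; see also [6, §9]). Write $\operatorname{mnc}$ for the Kuratowski measure of non-compactness, and let $\Omega\subset E$ be bounded and open. Call a continuous map $\mathcal H:[0,1]\times\overline\Omega\to E$ *admissible* if
$$\operatorname{mnc}\mathcal H([0,1]\times Y)\le\tfrac12\operatorname{mnc}Y\qquad\text{for all }Y\subset\overline\Omega .$$
We need the following standard facts.

* The set $\{(s,A):A=\mathcal H(s,A)\}$ is compact.
* If it avoids $[0,1]\times\partial\Omega$, then $\deg(I-\mathcal H(s,\cdot),\Omega)$ is defined and independent of $s$. It agrees with the Leray–Schauder degree for compact maps.
* If this degree is non-zero, the set contains a compact connected subset meeting both $s=0$ and $s=1$. This is the Leray–Schauder continuation principle.

**Step 1: admissibility.** Let $\Omega$ be the open $\delta$-neighbourhood of $\mathcal A$ in $E$. Choose $\delta$ so small that $0\notin\overline\Omega$, that Lemmas 5.2 and 5.3 apply within distance $\delta$ of $\mathcal A$, and that $4\delta\|B_\varepsilon\|\le\frac18$ for all small $\varepsilon\ge0$.

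Cover $\overline\Omega$ by finitely many balls of radius $2\delta$ with centres $A^i\in\mathcal A$. By Lemmas 6.2 and 6.3, there is $\varepsilon_0>0$ such that
$$T_\varepsilon-2B_0(A^i,\cdot)$$
is $\frac14$-Lipschitz on the $i$-th ball for all $\varepsilon\in[0,\varepsilon_0]$.

If $Y$ is a subset of this ball with diameter $t$, these maps send $[0,\varepsilon_0]\times Y$ into the closed $t/4$-neighbourhood of a compact curve. The operators $B_0(A^i,\cdot)$ are compact. Hence $(T_\varepsilon)_{0\le\varepsilon\le\varepsilon_0}$ is an admissible homotopy.

**Step 2: the degree at $\varepsilon=0$.** Put $\Pi_s=(1-s)I+s\Pi$. This map is non-expansive and fixes $\mathcal A$, so it preserves $\overline\Omega$. Consider
$$\mathcal H_1(s,\cdot)=\operatorname{Re}T_0+is\operatorname{Im}T_0,\qquad\mathcal H_2(s,\cdot)=T^r\Pi_s .$$
Both are admissible, because $\operatorname{Re}$ and $\Pi$ are non-expansive and $\operatorname{mnc}$ is unchanged by taking convex hulls.

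Let $\phi\in\overline\Omega$ be a fixed point of $\mathcal H_2(s,\cdot)$. By Lemma 5.2,
$$\operatorname{dist}(\phi,\mathcal C)\le\tfrac12\operatorname{dist}(\Pi_s\phi,\mathcal C)\le\tfrac12\operatorname{dist}(\phi,\mathcal C).$$
So $\phi\in\mathcal C$, and therefore $\phi\in\mathcal A$.

A fixed point of $\mathcal H_1(s,\cdot)$ in $\overline\Omega$ has the form $(P+i\psi)\mathbf e$, where $P\in E_r$, $\psi\in E_i$ and $\psi=-sK_P\psi$. Lemma 5.3 gives $\psi=0$. It is then a fixed point of $T^r=\mathcal H_2(0,\cdot)$, and so belongs to $\mathcal A$.

Thus the fixed points of $T_0$ in $\overline\Omega$ are exactly the points of $\mathcal A$. By Proposition 4.2,
$$\deg(I-T_0,\Omega)=\deg(I-T^r,\Omega)=\deg(I-T_0\Pi,\Omega)=-1 .$$

**Step 3: continuation.** The set of solutions of $A=T_\varepsilon(A)$ in $[0,\varepsilon_0]\times\overline\Omega$ is compact. Its slice at $\varepsilon=0$ is $\mathcal A\subset\Omega$. After decreasing $\varepsilon_0$, it therefore avoids $[0,\varepsilon_0]\times\partial\Omega$. So it contains a compact connected set $\tilde\Gamma$ whose projection onto the first coordinate is $[0,\varepsilon_0]$.

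Let $\Gamma$ be the image of $\tilde\Gamma$ under
$$(\varepsilon,A)\mapsto(\sigma\varepsilon^2,\ \varepsilon^2J_\varepsilon A)\quad(\varepsilon>0),\qquad(0,A)\mapsto(0,0).$$
By (6.4), this map is continuous into $\mathbb R\times H^3$. For $\varepsilon>0$, the function $u=\varepsilon^2J_\varepsilon A$ is a non-zero $D_N$-invariant solution of (1.2). It is smooth by elliptic regularity.

**Step 4: exponential decay.** Fix $\varepsilon>0$; in this step constants may depend on $\varepsilon$ and $u$. The operator $L(-\Delta,\mu):H^2\to L^2$ is invertible, and $|L(-\Delta,\mu)u|\le C|z|^2$. Here $z=(u,\nabla u)\in H^2$ tends to zero at infinity.

For $R\ge1$ let $\chi=\beta\langle x\rangle/(1+\langle x\rangle/R)$. Its first and second derivatives are $O(\beta)$, uniformly in $R$. Hence
$$\|e^\chi u\|_{H^2}\le C\beta\|e^\chi u\|_{H^1}+C\big\|e^\chi|z|^2\big\|_{L^2}.$$
For small $\beta>0$, the first term can be absorbed on the left. So can the part of the second term outside a sufficiently large fixed disc. The remaining part is bounded independently of $R$. Letting $R\to\infty$ gives $e^{\beta\langle x\rangle}u\in H^2\subset L^\infty$. This proves assertion 1.

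**Step 5: asymptotics.** Put
$$\mathcal P_\varepsilon\phi(x)=\sum_l\phi(\varepsilon\gamma_l^{-1}x)\,e^{i\kappa_l\cdot x}.$$
For $\phi=A\mathbf e$ with $A\in\mathcal A$, this is the sum appearing in assertion 2.

By compactness, it suffices to consider a sequence $(\varepsilon,A^\varepsilon)\in\tilde\Gamma$ with $\varepsilon\to0$ and $A^\varepsilon\to A\in\mathcal A$, and to prove that $J_\varepsilon A^\varepsilon-\mathcal P_\varepsilon A\to0$ uniformly.

Given $t\in(0,1)$, choose $A'\in E$ with $\widehat{A'}\in C_c^\infty$ and $\|A'-A\|_E<t$. Then, in $L^\infty$,
$$\begin{aligned}J_\varepsilon A^\varepsilon&=J_\varepsilon B_\varepsilon(A',A')+O(t)+o(1)\\&=J_\varepsilon B_0(A',A')+O(t)+o(1)\\&=\mathcal P_\varepsilon B_0(A',A')+O(t)+o(1)\\&=\mathcal P_\varepsilon A+O(t)+o(1).\end{aligned}$$
The four equalities are justified as follows.

* The first follows from (6.2) and the $L^\infty$ bounds in Lemmas 6.1 and 6.2.
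* In the second, the difference $W$ of the two main terms has spectrum in a set of area $O(\varepsilon^2)$. So $\|W\|_{L^\infty}\le C_{A'}\|W\|_\varepsilon$, and this tends to zero by Lemma 6.3.
* The third holds because $B_0(A',A')$ has compact spectrum, on which $\langle\xi_1\rangle/w(k_1+\varepsilon\xi)\to1$ uniformly.
* The fourth follows from $A=B_0(A,A)$ and the $L^\infty$ bound in Lemma 2.1.

The constants in $O(t)$ do not depend on $A'$, and $t$ is arbitrary. This proves assertion 2.

**Step 6: exact symmetry.** A closed subgroup of $O(2)$ that strictly contains $D_N$ contains a rotation by an angle in $[2\pi/(3N),\pi/N]$. Suppose solutions with such a symmetry existed along a sequence $\varepsilon\to0$.

By Step 5, a subsequence of $\varepsilon^{-2}u$ converges locally uniformly to $A(0)\sum_l\cos(\kappa_l\cdot x)\,\mathbf e$, where $A(0)\ge1$. This limit would be invariant under a rotation by an angle in the same interval. Its spectrum $\Lambda$ is invariant under no such rotation. This contradiction proves assertion 3. ∎
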